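\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dS}{\mathrm{dS}}
\newcommand{\TT}{\mathrm{TT}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}

\begin{document}
\title[Stability of Freund--Rubin compactifications]{Global nonlinear stability of Freund--Rubin compactifications to de Sitter space}
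\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Freund--Rubin solutions $\dS_{n+1}\times M$ of the Einstein equations coupled to a differential form are globally nonlinearly stable, without symmetry assumptions, whenever the known conditions for linear stability hold strictly. This includes the solutions $\dS_4\times\Sph^2$ of the six-dimensional Einstein--Maxwell equations, for the sharp range of the flux. The perturbed spacetimes are geodesically complete, and the extra dimensions return to their original size and shape at an exponential rate. The proof compares the solution, over each point of future infinity, with an exact model obtained by freezing the metric there. We construct a wave map gauge in which the only non-decaying modes of the model come from changing the frozen metric, and these do not affect the nonlinear analysis.
\end{abstract}

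\maketitle

\section{Introduction}

This paper concerns the stability of compact extra dimensions in general relativity. A Kaluza--Klein theory describes the universe as the product of a large spacetime and a small compact manifold $M$. A basic question is whether such a product survives perturbations which depend on the point of $M$; Penrose \cite{Pe} argued, for Ricci-flat $M$, that they should produce singularities. We answer this question for the standard model in which the size of $M$ is fixed dynamically and the large factor undergoes accelerated expansion, namely the Freund--Rubin solutions \cite{FR,RSS} with a de Sitter factor.

To describe these, let $n,q\geq2$. The unknowns are a metric $g$ of signature $(-,+,\dots,+)$ and a $q$-form $F$ on a manifold of dimension $n+1+q$, and the equations are
\begin{equation}\label{EqField}
\Ric(g)=\Lambda g+\tfrac12\bigl(F\circ F-\theta|F|^2g\bigr),\qquad dF=0,\qquad d{\star}F=0.
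\end{equation}
Here $\theta=\frac{q-1}{n+q-1}$ and $(F\circ F)(X,Y)=\langle\iota_XF,\iota_YF\rangle$, and wedge products of orthonormal spacelike covectors have norm one. For $q=2$ these are the Einstein--Maxwell equations. Let $c>0$, and put
\[
b=c^2/2,\qquad k=n+b,\qquad\Lambda=n+\theta b.
\]
Let $(M,g_M)$ be a closed, connected, oriented $q$-manifold with $\Ric(g_M)=kg_M$, and let $\gamma$ be the round metric on $\Sph^n$. Then
\begin{equation}\label{EqFR}
\bar g=-dt^2+\cosh^2(t)\,\gamma+g_M,\qquad\bar F=c\,\vol_M
\end{equation}
solves \eqref{EqField} on $\R\times\Sph^n\times M$. We have scaled the Hubble constant to $1$, so $M$ is small compared to the cosmological horizon when $b$ is large. We assume:
\begin{enumerate}
\item[(S1)] $m_0^2:=2(n-1)\theta b-2n>0$.
\item[(S2)] Every eigenvalue $\lambda>0$ of the scalar Laplacian of $M$, other than $\frac{qk}{q-1}$, satisfies $\lambda>2n+2(n+1)\theta b$.
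\item[(S3)] The Einstein operator $\Delta_E=\nabla^*\nabla-2\mathring R$ of $M$ is positive definite on transverse traceless tensors.
\end{enumerate}
These are the strict forms of the linear stability conditions found in \cite{DFGHM,BDM,KM,HLZ}. They say that the scalar fields seen in $\dS_{n+1}$ which describe the size and shape of $M$ have positive squared mass. Our result, stated precisely in Theorem~\ref{ThmMain}, is that they suffice for the nonlinear problem.

\begin{thm}\label{ThmIntro}
Assume \textup{(S1)--(S3)}. Then all smooth initial data for \eqref{EqField} which are close, in a high Sobolev norm, to the data of \eqref{EqFR} at $t=0$ and carry the same fluxes through $M$ have a causally geodesically complete development. As $t\to\pm\infty$, the solution approaches $(-dt^2+\cosh^2(t)\gamma_\pm+g_M,\ \bar F)$ at an exponential rate, where $\gamma_\pm$ are metrics on $\Sph^n$ close to $\gamma$.
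\end{thm}

If $H^{n+1}(M;\R)=0$, the assumption on the fluxes merely selects the background; see Corollary~\ref{CorOpen}. On round spheres (S3) always holds, and (S2) reads $b\,[nq(q-3)-2(q-1)]<2n(n+q-1)$. With four large dimensions, $n=3$, we thus obtain the stability of:
\begin{enumerate}
\item $\dS_4\times\Sph^2$ for all $b>6$;
\item $\dS_4\times\Sph^3$ for all $b>15/4$;
\item $\dS_4\times\Sph^4$ for $3<b<6$.
\end{enumerate}
The lower bounds are sharp; see Remark~\ref{RmkSharp}. For $\dS_4\times\Sph^q$ with $q\geq5$, conditions (S1) and (S2) are incompatible, in agreement with \cite{BDM}.

Our approach is taken from the work of Hintz and Vasy \cite{HV15} on semilinear waves. They study an asymptotically de Sitter space one point of future infinity at a time. Near such a point, the wave operator is modeled on that of exact de Sitter space, with the metric frozen at the point, and the resonances of the model decide which nonlinear equations can be solved. A resonance at zero is harmless if the nonlinearity only sees derivatives of the resonant state. Estimates which are uniform in the point then combine to a global statement; see \cite[\S\S2.2 and 4.5]{HV15}. In our problem a whole copy of $M$ lies over each point of future infinity. The zero resonance is the freedom to change the frozen metric, and it drops out because the equations are invariant under linear changes of the expanding coordinates. We only need the action of the model on fields independent of these coordinates, that is, its indicial operator; for scalar waves the relation between indicial roots and resonances is explained in \cite{Va}.

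Two difficulties arise which are absent for de Sitter space itself. First, the usual wave map gauge has non-decaying modes, since the identity map of a sphere is not a strictly stable harmonic map. We remove them by coupling the choice of time function to the volume of the fibers; see \eqref{EqGauge} and Remark~\ref{RmkGauge}. Second, $M$ does not expand. Null geodesics which wind around $M$ are trapped, derivatives along $M$ are not red-shifted, and the model has infinitely many modes with the same decay rate. We therefore accept a fixed loss of derivatives in the linear theory. It is recovered by interpolation with a high order energy, whose growth rate does not depend on the order. This device is borrowed from work on stable big bang formation, for instance \cite{FRS}.

We now discuss earlier work. The stability of de Sitter space is due to Friedrich \cite{Fr}, with extensions by Anderson \cite{An} and Ringstr\"om \cite{Ri}. These proofs use the expansion of all spatial directions. Gauge source terms which produce decay appear in \cite{Ri}. The separation of physical and pure gauge modes is central to the work of Hintz and Vasy on Kerr--de Sitter black holes \cite{HV18}, and their analysis of the expanding region \cite{HV24}, which is based on indicial roots, is the closest to ours in method. For products with a flat torus, stability under perturbations which are constant along the torus was shown by Wyatt \cite{Wy} and by Branding, Fajman and Kr\"oncke \cite{BFK}. Huneau, Stingo and Wyatt \cite{HSW} treat general perturbations of $\R^{1+3}\times\Sph^1$. Curved internal spaces, of special holonomy, are allowed by Andersson, Blue, Wyatt and Yau \cite{ABWY}, who need at least nine large spatial dimensions. For the solutions \eqref{EqFR}, there are the linear analyses cited above, and numerical evolutions of symmetric perturbations \cite{CEJ}. To our knowledge, Theorem~\ref{ThmIntro} is the first nonlinear stability theorem without symmetry for a Freund--Rubin solution, and the first for a compactification to four dimensions with curved internal space. The mass formulas below are not new, but we derive them, since we need estimates for the inhomogeneous equations. We do not treat compactifications to Minkowski or anti-de Sitter space.

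In \S\ref{SecSetup} we fix the gauge and introduce the model. In \S\ref{SecLinear} we prove decay for its linearization, and in \S\ref{SecNonlinear} we pass to the nonlinear problem.

\section{Freund--Rubin spacetimes: the gauge and the model}\label{SecSetup}

\subsection{The internal space}\label{SubsecM}
On $M$ we identify vector fields and 1-forms, and write $\Delta=dd^*+d^*d\geq0$. We use the following standard consequences of $\Ric(g_M)=kg_M$, $k>0$; see \cite{Be}.
\begin{enumerate}
\item There are no nonzero harmonic 1-forms.
\item If $\Delta w=\lambda w$, the trace-free Hessian of $w$ has squared $L^2$ norm $\lambda(\frac{q-1}{q}\lambda-k)\|w\|^2$. Thus positive eigenvalues are at least $\frac{qk}{q-1}>k$. We denote the eigenspace for $\frac{qk}{q-1}$ by $\cC$. It is trivial unless $M$ is a round sphere.
\item If $d^*W=0$, then $\|L_Wg_M\|^2=2\langle(\Delta-2k)W,W\rangle$. Thus $\Delta-2k\geq0$ on coclosed 1-forms, and its kernel there consists of the Killing fields.
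\item Every symmetric 2-tensor can be written as $h^\TT+L_Wg_M+2\pi g_M$, with $h^\TT$ transverse traceless and $\pi$ a function. The pieces can be chosen to depend linearly, and continuously in all Sobolev spaces, on the tensor. The operator $\Delta_E$ preserves transverse traceless tensors.
\end{enumerate}

\subsection{The gauge}\label{SubsecGauge}
Let $\Sigma=\Sph^n\times M$, and let $\widehat\nabla$ be the Levi-Civita connection of $dt^2+\gamma+g_M$ on $\R\times\Sigma$. For a Lorentzian metric $g$, let $\tau(g)=\tr_g(\widehat\nabla-\nabla^g)$ be the tension field of the identity map. Split the $g$-gradient of $t$ as $X^0\pa_t+X_{\Sph}+X_M$ according to the three factors, and let $V=\frac12(\tr_{g_M}(g|_{TM})-q)$. With $\kappa=\sqrt k$, our gauge condition is $\Upsilon(g)=0$, where
\begin{equation}\label{EqGauge}
\Upsilon(g)=\tau(g)+\tanh(t)\Bigl[\Bigl(n+\frac\kappa2(X^0+1)-\kappa V\Bigr)\pa_t+X_{\Sph}+\kappa X_M\Bigr].
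\end{equation}
We have $\Upsilon(\bar g)=0$, and the condition is invariant under $t\mapsto-t$.

The \emph{reduced system} consists of the Einstein equation in \eqref{EqField} with $\frac12L_\Upsilon g$ added to its left side, together with $\iota_\nu dF=0$ and $\iota_\nu d{\star}F=0$. Here $\nu$ is the $g$-normal of the level sets of $t$. The bracket in \eqref{EqGauge} contains no derivatives of $g$. Hence this is a quasilinear wave equation for $g$ coupled to a symmetric hyperbolic system for $F$.

An initial data set consists of a metric and a second fundamental form on $\Sigma$, and of the pullbacks of $F$ and $\star F$ to $\Sigma$. It is required to satisfy the Hamiltonian and momentum constraints, and the two forms must be closed. We take unit lapse and zero shift at $t=0$, and determine their time derivatives from $\Upsilon=0$. The usual argument \cite{CB,Ri} shows that the solution of the reduced system solves \eqref{EqField} and $\Upsilon=0$. Indeed, $dF$ and $d{\star}F$ are invariant under the flow of $\nu$ and vanish initially, and then by the Bianchi identity $\Upsilon$ solves a homogeneous linear wave equation with vanishing data.

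We say that the data \emph{carry the fluxes of $\bar F$} if, for some $x\in\Sph^n$,
\begin{equation}\label{EqFlux}
\int_{\{x\}\times M}F=\int_M\bar F,\qquad\text{and the pullback of $\star F$ to $\{x\}\times M$ is exact.}
\end{equation}
Since $F$ and $\star F$ are closed, \eqref{EqFlux} then holds on every fiber at every time.

\subsection{The model at a point of future infinity}\label{SubsecModel}
On $\R_t\times\R^n_x\times M$, let
\[
g_0=-dt^2+e^{2t}|dx|^2+g_M.
\]
Define $\Upsilon_0$ by \eqref{EqGauge}, with $\gamma$ replaced by $|dx|^2$ and $\tanh t$ by $1$. For every constant scalar product $G$ on $\R^n$, the pair $(-dt^2+e^{2t}G+g_M,\bar F)$ solves \eqref{EqField} and $\Upsilon_0=0$.

We consider perturbations $(h,f)$ of $(g_0,\bar F)$ which are independent of $x$. Components are taken in the coframe $e^0=dt$, $e^i=e^tdx^i$, with $\mu,\nu\in\{0,\dots,n\}$ and $i,j\in\{1,\dots,n\}$. A prime is the $t$-derivative of a component. Thus $h$ consists of functions $u_{\mu\nu}$, 1-forms $h_\mu$ and a symmetric tensor $h_M$ on $M$, all depending on $t$. We write
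\begin{equation}\label{EqComponents}
\begin{gathered}
u_{00}=-2\Phi,\qquad u_{ij}=2\zeta\delta_{ij}+u^\circ_{ij},\qquad \textstyle\sum_iu^\circ_{ii}=0,\\
f=\sum_I\bigl(e^I\wedge B_I+dt\wedge e^I\wedge E_I\bigr),
\end{gathered}
\end{equation}
where $I\subset\{1,\dots,n\}$, and $B_I$, $E_I$ are forms on $M$. Define a function $\sigma$ and 1-forms $f_\mu$, $z_\mu$ by
\[
B_\emptyset=c\sigma\vol_M,\quad E_\emptyset=c\,\iota_{f_0}\vol_M,\quad B_i=c\,\iota_{f_i}\vol_M,\quad z_\mu=f_\mu-h_\mu.
\]
Let $Ph$ be the tensor whose $ij$-components are the means of the $u_{ij}$ over $M$, and whose other components vanish.

Let $\cL(h,f)$ be the list consisting of the linearizations of \eqref{EqField} and of $\Upsilon_0$, the mean of $\sigma$, and the harmonic part of $E_{\{1,\dots,n\}}$. The last two entries are the linearization of \eqref{EqFlux}. The coefficients of $\cL$ do not depend on $t$. By varying $G$, we see that
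\begin{equation}\label{EqZeroMode}
\cL(h,0)=0\qquad\text{if }h=Ph\text{ and }h'=0.
\end{equation}

\section{The linear framework}\label{SecLinear}

\subsection{The linearized equations}
Let $\xi=\xi^0\pa_t+\sum\xi^i\pa_{x^i}+W$ be independent of $x$, with $W$ tangent to $M$. The nonzero components of the pure gauge perturbation $L_\xi(g_0,\bar F)$ are
\begin{equation}\label{EqPureGauge}
\begin{gathered}
\Phi=(\xi^0)',\quad\zeta=\xi^0,\quad u_{0i}=e^t(\xi^i)',\quad h_0=W'-d\xi^0,\quad h_i=e^td\xi^i,\\
h_M=L_Wg_M,\quad\sigma=\dv W,\quad f_0=W'.
\end{gathered}
\end{equation}
Such a perturbation is annihilated by all entries of $\cL$ other than the gauge entry. We say that $(h,f)$ is in \emph{normal form} if
\begin{equation}\label{EqNormal}
h_M=h^\TT+2\pi g_M,\qquad\sigma\perp\cC,\qquad d^*h_\mu=0.
\end{equation}
Any perturbation can be put in normal form by subtracting \eqref{EqPureGauge}. First choose $W$ by \S\ref{SubsecM}(4). Next add $dw$, $w\in\cC$, to $W$; this changes $h_M$ by a multiple of $g_M$ and arranges $\sigma\perp\cC$. Finally choose $\xi^0,\xi^i$ of mean zero by the Hodge decomposition. This $\xi$ is obtained from $(h,f)$ by one $t$-derivative and by linear operators on $M$ of finite order.

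Write $\cK=\pa_t^2+n\pa_t$, and for a perturbation in normal form put
\[
\eta=\zeta'-\Phi,\qquad w=\Phi+n\zeta+(q-2)\pi.
\]

\begin{lemma}\label{LemmaEquations}
For $(h,f)$ in normal form, the linearized Maxwell equations are, with $l=|I|$,
\begin{align}
B_I'+lB_I&=(-1)^ldE_I,&dB_I&=0,\label{EqM1}\\
\widetilde E_I'+(n-l)\widetilde E_I&=-(-1)^ld^*\widetilde B_I,&d^*\widetilde E_I&=0.\label{EqM2}
\end{align}
Here $\widetilde E_I=E_I$ and $\widetilde B_I=B_I$, except that
\[
\widetilde B_\emptyset=c\bigl(\sigma-2(q-1)\pi+w\bigr)\vol_M,\quad\widetilde E_\emptyset=c\,\iota_{z_0}\vol_M,\quad\widetilde B_i=c\,\iota_{z_i}\vol_M.
\]
The components of the linearized Einstein equation other than the $00$-component are
\begin{gather}
\tfrac12(\cK+\Delta_E)h^\TT+\bigl((\cK+\Delta+m_0^2)\pi-2(1-\theta)b\sigma\bigr)g_M=\nabla^2w+\tfrac12L_{h_0'+nh_0}g_M,\label{EqMM}\\
\tfrac12(\Delta-2k)h_0-d\bigl(n\eta+n\zeta+(q-1)\pi'\bigr)=bz_0,\label{Eq0M}\\
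\tfrac12(\cK+n-1+\Delta-2k)h_i-\tfrac12d\bigl(u_{0i}'+(n+1)u_{0i}\bigr)=bz_i,\label{EqiM}\\
\Delta u_{0i}=0,\qquad(\cK+\Delta)u^\circ_{ij}=0,\label{Eqij}\\
\eta'+2n\eta+\Delta\zeta+q\pi'=-2\theta b(\sigma-q\pi).\label{Eqii}
\end{gather}
\end{lemma}

\begin{proof}
Equation \eqref{EqM1} is $df=0$. The variation of $\star F$ is $\star\widetilde f$, where
\[
\widetilde f=f+\tfrac12(\tr u-\tr h_M)\bar F-c\,e^\mu\wedge\iota_{h_\mu}\vol_M.
\]
Since $\frac12\tr u=\Phi+n\zeta$ and $\frac12\tr h_M=q\pi$, the components of $\widetilde f$ are $\widetilde B_I,\widetilde E_I$. Equation \eqref{EqM2} is $d{\star}\widetilde f=0$.

The variation of $|F|^2$ is $4b\phi$, where $\phi=\sigma-q\pi$. The de Sitter, mixed and internal parts of the variation of the right side of the Einstein equation are therefore
\begin{equation}\label{EqRHS}
nu_{\mu\nu}-2\theta b\phi\,(g_0)_{\mu\nu},\qquad kh_\mu+bz_\mu,\qquad kh_M+2(1-\theta)b\phi\,g_M.
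\end{equation}
The variation of the Ricci tensor is $\frac12\Delta_Lh+\frac12L_Yg_0$, where $\Delta_L$ is the Lichnerowicz Laplacian and $Y=\dv h-\frac12d\tr h$. Let $D$ be the connection of the de Sitter factor. On the product, \eqref{EqNormal} gives the three parts as
\begin{gather*}
\Ric'_{\dS}[u]_{\mu\nu}+\tfrac12\Delta u_{\mu\nu}-qD_\mu D_\nu\pi,\\
\tfrac12\bigl(-D^\nu(D_\nu h_\mu-D_\mu h_\nu)+\Delta h_\mu\bigr)+\tfrac12d\bigl(D^\nu u_{\nu\mu}-D_\mu\tr u-2(q-1)D_\mu\pi\bigr),\\
\tfrac12(\cK+\Delta_E+2k)h^\TT+(\cK\pi+\Delta\pi)g_M-\nabla^2w+\tfrac12L_{D^\mu h_\mu}g_M.
\end{gather*}
Here $\Ric'_{\dS}$ is the linearized Ricci operator of $\dS_{n+1}$. For fields independent of $x$ one has
\begin{gather*}
D^\mu h_\mu=-h_0'-nh_0,\qquad D_iD_j\pi=-\pi'\delta_{ij},\\
D^\nu u_{\nu0}=2\Phi'+2n\Phi-2n\zeta,\qquad D^\nu u_{\nu i}=-u_{0i}'-(n+1)u_{0i}.
\end{gather*}
The expression $-D^\nu(D_\nu h_\mu-D_\mu h_\nu)$ vanishes for $\mu=0$, and equals $(\cK+n-1)h_i$ for $\mu=i$. The tensor $\Ric'_{\dS}[u]-nu$ has $ij$-components $(\eta'+2n\eta)\delta_{ij}+\frac12\cK u^\circ_{ij}$ and vanishing $0i$-components. Comparing with \eqref{EqRHS}, and using $m_0^2=2q(1-\theta)b-2k$, we obtain \eqref{EqMM}--\eqref{Eqii}.
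\end{proof}

\begin{lemma}\label{LemmaGauge}
The linearization of $\Upsilon_0$, applied to $L_\xi g_0$, has the components
\begin{equation}\label{EqGaugeModes}
\begin{gathered}
(\cK+\kappa\pa_t+\Delta)\xi^0-\kappa\dv W,\qquad(\cK+\kappa\pa_t+\Delta-2k)W-\kappa\,d\xi^0,\\
e^t(\cK+\pa_t+\Delta)\xi^i.
\end{gathered}
\end{equation}
It annihilates tensors whose only components are functions $u^\circ_{ij}(t)$.
\end{lemma}

\begin{proof}
The vector field $\tau(g_0)=-n\pa_t$ is parallel for $\widehat\nabla$. Hence the variation of $\tau$ is minus the Jacobi operator of the identity map, applied to $\xi$. Its coordinate components are $(\cK+\Delta)\xi^0$, $(\cK+\Delta)\xi^i$ and $(\cK+\nabla^*\nabla-k)W=(\cK+\Delta-2k)W$. By \eqref{EqPureGauge}, the variations of $X^0$, $X_{\Sph}$, $X_M$ and $V$ are $2(\xi^0)'$, $(\xi^i)'\pa_{x^i}$, $W'-d\xi^0$ and $\dv W$. This gives \eqref{EqGaugeModes}. A perturbation $u^\circ_{ij}(t)$ changes neither these quantities nor the volume form, and so it does not change $\tau$.
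\end{proof}

\subsection{Decay modulo the zero mode}
For $\alpha>0$, $r\in\mathbb N$ and fields on $[0,T]\times M$, set
\[
\|v\|_r=\sup_{0\leq t\leq T}e^{\alpha t}\sum_{j\leq r}\|\pa_t^jv(t)\|_{H^r(M)},\qquad|v|_r=\sum_{j\leq r}\|\pa_t^jv(0)\|_{H^r(M)}.
\]

\begin{thm}\label{ThmLinear}
Assume \textup{(S1)--(S3)}. There exists $\alpha\in(0,\frac12]$ such that for every $r$ there are $r'$ and $C$ with
\[
\|(h',\,h-Ph,\,f)\|_r\leq C\bigl(\|\cL(h,f)\|_{r'}+|(h,f)|_{r'}\bigr)
\]
for all $T>0$ and all smooth $(h,f)$ on $[0,T]\times M$.
\end{thm}

\begin{proof}
For quantities depending linearly on $(h,f)$, write $v\equiv\widetilde v$ if, for every $r$, the norm $\|v-\widetilde v\|_r$ is bounded by the right side above for some $r'$ and $C$ independent of $T,h,f$. This relation is preserved by $\pa_t$ and by linear operators on $M$ of finite order. We must show that $h'$, $h-Ph$ and $f$ are $\equiv0$.

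We use the following observation repeatedly. Suppose that $v$ satisfies a differential equation in $t$ up to a term $\equiv0$, and that its initial values are bounded by some $|(h,f)|_{r'}$. Suppose that on the eigenspaces of a self-adjoint elliptic operator on $M$, the equation is a first order system $v'=Av$, with matrices $A$ of fixed size $d$ and of norm polynomially bounded in the eigenvalue. If all eigenvalues $s$ of these matrices satisfy $\re s\leq-2\alpha$, then $v\equiv0$. Indeed, Schur triangularization gives
\[
\|e^{tA}\|\leq C_{d,\alpha}(1+\|A\|)^{d-1}e^{-3\alpha t/2}.
\]
Duhamel's formula then bounds $v$ with a fixed loss of derivatives, and the equation bounds its $t$-derivatives. We call an equation \emph{stable} if its characteristic roots satisfy $\sup\re s<0$. For example, $v''+pv'+m^2v\equiv0$ is stable if $p>0$ and the values of $m^2$ are bounded below by a positive number. Finitely many stable equations occur below, and we choose $\alpha$ small enough for all of them.

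Subtract a pure gauge term to bring $(h,f)$ into normal form. In Steps 1--4 we work with this normal form, for which the equations of Lemma~\ref{LemmaEquations} hold with $\equiv$ in place of equality.

\emph{Step 1: components with two or more spatial indices.} For $2\leq l\leq n$, equations \eqref{EqM1}--\eqref{EqM2} give
\[
\bigl((\pa_t+l)(\pa_t+n-l)+\Delta\bigr)E_I\equiv0.
\]
This is stable if $l<n$. If $l=n$, it is stable on the complement of the harmonic forms, and the harmonic part of $E_I$ is an entry of $\cL(h,f)$. Hence $E_I\equiv0$, and then $B_I\equiv0$ by \eqref{EqM1}.

By \eqref{Eqij}, $u^\circ_{ij}\equiv\bar u^\circ_{ij}$, where a bar over a component denotes its mean over $M$. Moreover $(\pa_t+n)(\bar u^\circ_{ij})'\equiv0$, so $(\bar u^\circ_{ij})'\equiv0$.

\emph{Step 2: components with one spatial index.} The constraint $dB_i\equiv0$ says $d^*f_i\equiv0$, so $d^*z_i\equiv0$ as well. Eliminate $E_i$ from \eqref{EqM1}--\eqref{EqM2}, and take the coclosed part of \eqref{EqiM}. Since $k=n+b$, on coclosed eigenforms with eigenvalue $\lambda\geq2k$ we get
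\[
(\pa_t+1)(\pa_t+n-1)\begin{pmatrix}h_i\\f_i\end{pmatrix}+\begin{pmatrix}\lambda-2n&-2b\\-\lambda&\lambda\end{pmatrix}\begin{pmatrix}h_i\\f_i\end{pmatrix}\equiv0.
\]
The matrix has real eigenvalues, positive trace, and determinant $\lambda(\lambda-2k)\geq0$. Its eigenvalues are therefore non-negative, and all characteristic roots have $\re s\leq-1$. Thus $h_i\equiv f_i\equiv0$. Now \eqref{EqM2} gives $(\pa_t+n-1)E_i\equiv0$, so $E_i\equiv0$. By \eqref{Eqij}, $u_{0i}\equiv\bar u_{0i}$.

\emph{Step 3: vectors and tensors on $M$.} The constraint $d^*\widetilde E_\emptyset\equiv0$ says $dz_0\equiv0$. By \S\ref{SubsecM}(1), $z_0\equiv dZ$ for a function $Z$ of mean zero. The coclosed part of \eqref{Eq0M} is then $(\Delta-2k)h_0\equiv0$. Hence $h_0\equiv K$, where $K(t)$ is the projection of $h_0$ to the Killing fields, and the last term of \eqref{EqMM} is $\equiv0$. The transverse traceless part of \eqref{EqMM} is stable by (S3), so $h^\TT\equiv0$.

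\emph{Step 4: scalars.} What remains of \eqref{EqMM} says that the trace-free Hessian of $w$ is $\equiv0$, and that
\begin{equation}\label{EqPi}
(\cK+\Delta+m_0^2)\pi+q^{-1}\Delta w\equiv2(1-\theta)b\sigma.
\end{equation}
For $I=\emptyset$, the evolution equations in \eqref{EqM1}--\eqref{EqM2} read
\begin{equation}\label{EqSigma}
\sigma'\equiv-\Delta Z,\qquad d(Z'+nZ)\equiv d\bigl(\sigma-2(q-1)\pi+w\bigr).
\end{equation}
We split functions on $M$ into three orthogonal parts.

On the complement of the constants and of $\cC$, we have $w\equiv0$ by \S\ref{SubsecM}(2). On an eigenspace with eigenvalue $\lambda$, equations \eqref{EqPi}--\eqref{EqSigma} give
\[
\cK\begin{pmatrix}\sigma\\\pi\end{pmatrix}+\begin{pmatrix}\lambda&-2(q-1)\lambda\\-2(1-\theta)b&\lambda+m_0^2\end{pmatrix}\begin{pmatrix}\sigma\\\pi\end{pmatrix}\equiv0.
\]
As $(q-1)(1-\theta)=n\theta$, the matrix has the eigenvalues
\begin{equation}\label{EqMasses}
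\lambda+\tfrac12m_0^2\pm\sqrt{\tfrac14m_0^4+4n\theta b\lambda}.
\end{equation}
They tend to infinity with $\lambda$. They are positive when $\lambda+m_0^2>4n\theta b$, which is the inequality in (S2). Hence $\sigma\equiv\pi\equiv0$, and so $Z\equiv0$.

On $\cC$ we have $\sigma=0$ by \eqref{EqNormal}. Then \eqref{EqSigma} gives $Z\equiv0$ and $w\equiv2(q-1)\pi$. Equation \eqref{EqPi} becomes $(\cK+\frac{qk}{q-1}+2k+m_0^2)\pi\equiv0$, so $\pi\equiv w\equiv0$.

On both of these parts we now have $\Phi\equiv-n\zeta$. The exact part of \eqref{Eq0M} gives $\eta+\zeta\equiv0$, that is, $\zeta'+(n+1)\zeta\equiv0$. Thus $\zeta\equiv\Phi\equiv0$ there.

On the constants, $\bar\sigma$ is an entry of $\cL(h,f)$. So \eqref{EqPi} reads $(\cK+m_0^2)\bar\pi\equiv0$, and $\bar\pi\equiv0$ by (S1). Then \eqref{Eqii} gives $(\pa_t+2n)\bar\eta\equiv0$, whence $\bar\Phi\equiv\bar\zeta'$.

\emph{Step 5: the gauge.} By Steps 1--4, the normal form is $\equiv$ the sum of $(\bar u^\circ,0)$ and a perturbation \eqref{EqPureGauge}. The latter has $\xi^0=\bar\zeta$, $e^t(\xi^i)'=\bar u_{0i}$ and $W'=K$, where we take $\xi^i$ and $W$ to vanish at $t=0$. Adding back the gauge term subtracted at the start, we find for the original perturbation
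\[
(h,f)\equiv L_\xi(g_0,\bar F)+(\bar u^\circ,0),\qquad(\bar u^\circ)'\equiv0,
\]
with a vector field $\xi$ whose initial values are bounded in terms of those of $(h,f)$. By Lemma~\ref{LemmaGauge}, the three expressions \eqref{EqGaugeModes} are $\equiv0$.

On eigenspaces with $\lambda>0$, the function $\Xi=e^t\xi^i$ satisfies
\[
\Xi''+(n-1)\Xi'+(\lambda-n)\Xi\equiv0.
\]
This is stable, since $\lambda>k>n$. The mean of $e^t(\xi^i)'$ is annihilated by $\pa_t+n$, up to $\equiv$. Therefore $e^td\xi^i\equiv0$ and $e^t(\xi^i)'\equiv0$.

Put $p=n+\kappa$. The equation for the coclosed part of $W$ is stable on the complement of the Killing fields. The $t$-derivatives of the Killing part of $W$ and of $\bar\xi^0$ are annihilated by $\pa_t+p$, up to $\equiv$, and so they are $\equiv0$.

Finally, let $d\psi$ be the exact part of $W$. On eigenspaces with $\lambda>0$,
\[
(\pa_t^2+p\pa_t)\begin{pmatrix}\xi^0\\\psi\end{pmatrix}+\begin{pmatrix}\lambda&\kappa\lambda\\-\kappa&\lambda-2k\end{pmatrix}\begin{pmatrix}\xi^0\\\psi\end{pmatrix}\equiv0.
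\]
Since $\kappa^2=k$, the matrix has the eigenvalues $m^2\pm i\kappa m$, where $m=\sqrt{\lambda-k}$ is at least $m_1=\sqrt{k/(q-1)}$. Write a characteristic root as $s=-p/2+\rho+i\omega$. Then
\[
\rho^2-\omega^2=p^2/4-m^2,\qquad2\rho\omega=\mp\kappa m.
\]
If $\rho>\kappa/2$, it follows that
\[
\frac{p^2}4-\rho^2=m^2\Bigl(1-\frac{\kappa^2}{4\rho^2}\Bigr)\geq m_1^2\Bigl(1-\frac{\kappa^2}{4\rho^2}\Bigr).
\]
As $p>\kappa$, this bounds $\rho$ by a number less than $p/2$ which is independent of $\lambda$. The system is thus stable, and $d\xi^0\equiv d\psi\equiv0$.

By \eqref{EqPureGauge}, all components of $L_\xi(g_0,\bar F)$ are now $\equiv0$, except that $\zeta\equiv\bar\xi^0$ with $(\bar\xi^0)'\equiv0$. This proves the theorem.
\end{proof}

\begin{rmk}\label{RmkGauge}
Without the term $\kappa V$ in \eqref{EqGauge}, the last matrix would be triangular, with the eigenvalue $\lambda-2k$. On the first spherical harmonics of $\Sph^q$ this is zero for $q=2$ and negative for $q\geq3$, so no amount of damping would produce decay.
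\end{rmk}

\section{The nonlinear problem}\label{SecNonlinear}

We return to $\R\times\Sigma$. We regard tensors as $t$-dependent sections of fixed bundles over $\Sigma$, by dividing by $\cosh t$ once for each lower index along $\Sph^n$. Norms and the derivatives $\pa=(\pa_t,\nabla^{\Sph},\nabla^M)$ refer to these rescaled components and to the metric $\gamma+g_M$. In particular, $C^j$ norms at a given time include $t$-derivatives. We write $|\pa^{\leq j}v|$ for the sum of the norms of all derivatives of order at most $j$. As before, $P$ takes the mean over $M$ of the components with two indices along $\Sph^n$. Put
\begin{gather*}
h=g-\bar g,\qquad f=F-\bar F,\qquad\cV=(\pa_th,\ h-Ph,\ f),\\
U=\bigl(h,\ \pa_th,\ (\cosh t)^{-1}\nabla^{\Sph}h,\ \nabla^Mh,\ f\bigr).
\end{gather*}

\subsection{High order estimates}

\begin{lemma}\label{LemmaEnergy}
There is $C_0\geq1$ with the following property. Let $N$ be large and even, and let $U$ come from a smooth solution of the reduced system on $[T_0,T]\subset[0,\infty)$. Suppose $\|U\|_{C^1}$ is sufficiently small there, depending on $N$. Then
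\[
\sum_{j\leq N}\|\pa_t^jU(t)\|_{H^{N-j}}\leq C_Ne^{C_0(t-T_0)}\Bigl(\|U(T_0)\|_{H^N}+\sup_{[T_0,t]}\|U\|_{L^2}\Bigr),
\]
where $C_N$ is independent of $T_0$ and $T$.
\end{lemma}

\begin{proof}
In rescaled components, the explicit $t$-dependence of the reduced system is through $\tanh t$ and $(\cosh t)^{-1}$, and $U=0$ is a solution. The standard first order reduction thus has the form
\begin{equation}\label{EqFirstOrder}
\pa_tU+\cA(t,h)\cdot\nabla U=\cB(t,U)U,
\end{equation}
with a positive definite symmetrizer $\cA^0(h)$. The coefficients are smooth, and are bounded with all derivatives uniformly in $t$. At $h=0$, the bundle maps $\cA$ and $\cA^0$ are built from $\gamma$ and $g_M$, so they are parallel on $\Sigma$.

Let $Q=(1+\nabla^*\nabla)^{N/2}$ and $\cE=\langle\cA^0QU,QU\rangle^{1/2}$. Then $\cE$ is comparable to $\|U\|_{H^N}$, with constants depending on $N$. Since $\cA(t,0)$ is parallel, the commutator of $\nabla^*\nabla$ with $\cA(t,0)\cdot\nabla$ is a first order operator, given by curvature terms. Hence $[Q,\cA(t,0)\cdot\nabla]$ has order $N-1$, as does $[Q,\cB(t,0)]$. By the Moser estimates \cite[Chapter~13]{Ta}, the nonlinear commutator and source terms are bounded in $L^2$ by $C_N\|U\|_{C^1}\|U\|_{H^N}$. The energy identity for $QU$ gives
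\[
\cE'\leq\bigl(C+C_N\|U\|_{C^1}\bigr)\cE+C_N\|U\|_{H^{N-1}}.
\]
The constant $C$ comes from $\cB(t,0)$ and does not depend on $N$. By interpolation, the last term is at most $\cE+C_N'\|U\|_{L^2}$. If $C_N\|U\|_{C^1}\leq1$, Gr\"onwall's inequality proves the case $j=0$ with $C_0=C+2$. Time derivatives are expressed by \eqref{EqFirstOrder} in terms of spatial ones, and the Moser estimates give $\|\pa_t^jU\|_{H^{N-j}}\leq C_N\|U\|_{H^N}$.
\end{proof}

\subsection{From the models to the global spacetime}
Fix $\alpha$ as in Theorem~\ref{ThmLinear}. Let $r'$ be the number which that theorem associates with $r=q+2$, and let $R\geq2r'+2$. Given a small $\eps>0$, put
\[
T_0=2\log(1/\eps),\qquad s=t-T_0,\qquad\text{so that }e^{-t}=\eps^2e^{-s}.
\]

\begin{lemma}\label{LemmaFreeze}
Let $(g,F)$ be a smooth solution of \eqref{EqField}, \eqref{EqFlux} and $\Upsilon=0$ on $[T_0,T]\times\Sigma$. Suppose that for some constant $A$,
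\begin{equation}\label{EqFreezeHyp}
|\pa^{\leq R}\cV|\leq A\eps e^{-2\alpha s/3},\qquad|\pa^{\leq R}(h,f)|\leq A\eps^2\ \text{ at }t=T_0.
\end{equation}
If $\eps$ is small, depending on $A$, then $|\cV|+|\nabla^M\cV|\leq C_A\eps^2e^{-\alpha s}$, with $C_A$ independent of $\eps$ and $T$.
\end{lemma}

\begin{proof}
Implied constants may depend on $A$. Integrating $\pa_th$ shows that $|\pa^{\leq R}h|=O(\eps)$. Fix $x_0\in\Sph^n$, and freeze the metric at $x_0$ and at the final time:
\[
G=\gamma(x_0)+(Ph)(T,x_0).
\]
This is a scalar product on $T_{x_0}\Sph^n$ close to $\gamma(x_0)$. Take normal coordinates for $\gamma$ at $x_0$, and change them linearly so that $G=4|dx|^2$. Then $\cosh^2(t)G=e^{2t}(1+O(e^{-2t}))|dx|^2$.

Let $(\widehat h,\widehat f)$ be the components of $(g-g_0,F-\bar F)$ at $x=x_0$, in the coframe of \S\ref{SubsecModel}. Up to a bounded change of frame and an error $O(e^{-2t})$, the tensor $\widehat h$ equals
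\[
h-(Ph)(T)=(h-Ph)-\int_t^TP\pa_th\,dt.
\]
Therefore $\widehat h$ and $\widehat f$ are $O(\eps e^{-2\alpha s/3})$, together with $R$ derivatives in $t$ and along $M$.

Now evaluate \eqref{EqField}, \eqref{EqFlux} and $\Upsilon=0$ at $x=x_0$, in the same coframe. Every $x$-derivative occurs in the combination $e^{-t}\pa_x$, and it acts on components whose derivatives are bounded. Replacing $\tanh t$ by $1$, and the connection of $\gamma$ by the flat one, likewise causes errors $O(e^{-t})$. Hence the $x$-independent pair $(g_0+\widehat h,\bar F+\widehat f)$ solves the nonlinear model equations up to $O(e^{-t})=O(\eps^2e^{-s})$. The model equations are independent of $t$ and are solved by $(g_0,\bar F)$. Taylor expansion gives
\[
\cL(\widehat h,\widehat f)=O(\eps^2e^{-4\alpha s/3})+O(\eps^2e^{-s})=O(\eps^2e^{-\alpha s}),
\]
together with $R-2$ derivatives.

By \eqref{EqZeroMode}, we may subtract the constant tensor $(P\widehat h)(T_0)$ from $\widehat h$ without changing the left side. After this subtraction, all derivatives of order at most $R$ are $O(\eps^2)$ at $t=T_0$, by \eqref{EqFreezeHyp}. We apply Theorem~\ref{ThmLinear} with the time variable $s$, and use $H^{q+2}(M)\subset C^1(M)$. This shows that $\widehat h'$, $\widehat h-P\widehat h$ and $\widehat f$ are $O(\eps^2e^{-\alpha s})$ in $C^1(M)$. These quantities agree with $\cV|_{x=x_0}$ up to a constant change of frame and errors $O(e^{-2t})$. All bounds are uniform in $x_0$.
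\end{proof}

We can now prove the precise form of Theorem~\ref{ThmIntro}.

\begin{thm}\label{ThmMain}
Assume \textup{(S1)--(S3)}. There is $\alpha_0>0$ such that for every integer $m\geq1$ there is $N$ with the following property. Given $\eps_0>0$, there is $\delta>0$ such that the following holds for all smooth initial data sets on $\Sph^n\times M$ which satisfy \eqref{EqFlux} and lie within $\delta$ of the data of \eqref{EqFR} at $t=0$, with the metric measured in $H^{N+1}$ and the other fields in $H^N$.

The maximal globally hyperbolic development is a smooth, causally geodesically complete solution $(g,F)$ of \eqref{EqField} on $\R\times\Sph^n\times M$. There are metrics $\gamma_\pm$ on $\Sph^n$, with $\|\gamma_\pm-\gamma\|_{C^m}\leq\eps_0$, such that for $\pm t\geq0$
\begin{equation}\label{EqMain}
\bigl\|g-(-dt^2+\cosh^2(t)\gamma_\pm+g_M)\bigr\|_{C^m}+\|F-\bar F\|_{C^m}\leq\eps_0e^{-\alpha_0|t|}.
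\end{equation}
\end{thm}

\begin{proof}
By time reversal it suffices to consider $t\geq0$. Take $R\geq\max(m,2r'+2)$. Since $C_0$ is independent of $N$, we can choose $N$ even and so large that
\begin{equation}\label{EqN}
\vartheta:=\frac{R}{N-(n+q+1)/2}>0\qquad\text{satisfies}\qquad\vartheta(\alpha+C_0)\leq\frac\alpha3.
\end{equation}
Let $\eps$ be small, depending on $N$. We solve the reduced system as in \S\ref{SubsecGauge}. By continuous dependence on the data, we can choose $\delta$ so that the solution exists on $[0,T_0+1]$ and satisfies $\|U\|_{H^N}\leq\eps^2$ there.

Suppose that the solution exists on $[T_0,T]$, where $T\geq T_0+1$, and that on this interval
\begin{equation}\label{EqBootstrap}
|\cV|\leq\eps e^{-\alpha s},\qquad|U|\leq\eps,\qquad\|U\|_{C^1}\leq\eps^{1/2}.
\end{equation}
This holds strictly for $T=T_0+1$. Let $J\subset[T_0,T]$ be an interval of length one containing $t$. Lemma~\ref{LemmaEnergy} gives
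\begin{equation}\label{EqTop}
\|U(t)\|_{H^N(\Sigma)}+\|\cV\|_{H^N(J\times\Sigma)}\leq C_N\eps e^{C_0s}.
\end{equation}
By the Gagliardo--Nirenberg inequality on $J\times\Sigma$ and \eqref{EqN},
\begin{equation}\label{EqInterp}
|\pa^{\leq R}\cV|\leq C_N(\eps e^{-\alpha s})^{1-\vartheta}(\eps e^{C_0s})^\vartheta\leq C_N\eps e^{-2\alpha s/3}.
\end{equation}
Integration in $t$ gives $|\pa^{\leq R}h|\leq C_N\eps$, and thus $\|U\|_{C^1}\leq C_N\eps$.

Lemma~\ref{LemmaEnergy} at $t=T_0$ and the Sobolev embedding provide the second condition in \eqref{EqFreezeHyp}. Lemma~\ref{LemmaFreeze} therefore gives
\[
|\cV|+|\nabla^M\cV|\leq C_N\eps^2e^{-\alpha s}.
\]
Integrating again, we get $|h|\leq C_N\eps^2$. Since $\nabla^Mh=\nabla^M(h-Ph)$ and $(\cosh t)^{-1}\leq2\eps^2$, it follows that $|U|\leq C_N\eps^2$.

For small $\eps$, all three bounds in \eqref{EqBootstrap} have been strictly improved, uniformly in $T$. By \eqref{EqTop} and the continuation criterion for symmetric hyperbolic systems \cite[Chapter~16]{Ta}, the solution exists for all $t\geq0$ and satisfies \eqref{EqInterp} for $t\geq T_0$.

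By \eqref{EqInterp}, $\gamma+Ph$ converges in $C^m$ to a metric $\gamma_+$ within $C_N\eps$ of $\gamma$. The left side of \eqref{EqMain} is at most $C_N\eps\min(1,e^{-2\alpha s/3})$. Since $\alpha\leq\frac12$, this is at most $C_N\eps^{1/3}e^{-2\alpha t/3}$. We obtain \eqref{EqMain} with $\alpha_0=2\alpha/3$ once $\eps$ is small.

It remains to prove completeness. We may assume that $\eps_0$ is small. A future causal vector $v$ then has length at most $C\,dt(v)$ in the metric $dt^2+\cosh^2(t)\gamma+g_M$. As $\Sigma$ is compact, the level sets of $t$ are Cauchy surfaces. By \eqref{EqMain}, along a future causal geodesic with tangent $v$ in $t\geq0$,
\[
\ddot t=-\cosh(t)\sinh(t)\,\gamma_+(v,v)+O(e^{-\alpha_0t})\dot t^2\leq Ce^{-\alpha_0t}\dot t^2.
\]
Thus $\log\dot t$ is bounded above, and $t$ tends to infinity only at infinite affine parameter. A causally geodesically complete spacetime has no proper extension, so the development is maximal.
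\end{proof}

\begin{cor}\label{CorOpen}
Suppose in addition that $H^{n+1}(M;\R)=0$, as is the case if $q\leq n$. Then Theorem~\ref{ThmMain} holds without \eqref{EqFlux}, provided that in its conclusion \eqref{EqFR} is replaced by the nearby Freund--Rubin solution with the same $\Lambda$ and with the flux of the data.
\end{cor}

\begin{proof}
The second condition in \eqref{EqFlux} is automatic. For fixed $\Lambda$ and $\widetilde b$ near $b$, there is a Freund--Rubin solution with $|F|^2=2\widetilde b$. Its Hubble constant $H$ satisfies $nH^2=\Lambda-\theta\widetilde b$, and its internal metric is the multiple of $g_M$ with Einstein constant $\widetilde k=\Lambda+(1-\theta)\widetilde b$. Its squared flux is a fixed multiple of $\widetilde b\,\widetilde k^{-q}$. At $\widetilde b=b$, the logarithmic derivative of this function is
\[
\frac1b-\frac{q(1-\theta)}k=-\frac{m_0^2}{2bk}\neq0.
\]
So every nearby value of the flux is attained. After scaling $H$ to $1$, these solutions are of the form \eqref{EqFR}, with parameter close to $b$. Conditions (S1)--(S3) are open in this parameter. The spectral gaps in \S\ref{SecLinear}, and hence all constants in the proof, can be chosen locally uniformly.
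\end{proof}

The metric $\gamma_+$ is invisible to any single observer, as the following form of the cosmic no-hair property shows.

\begin{cor}
In the setting of Theorem~\ref{ThmMain}, the past of any future inextendible causal curve lies, for large $t$, in a region $\{|y|\leq C\}\times M$ with coordinates $(t,y)$, on which $(g,F)$ converges exponentially in $C^m$ to the stationary solution
\[
\bigl(-dt^2+|dy-y\,dt|^2+g_M,\ \bar F\bigr).
\]
\end{cor}

\begin{proof}
The projection of a causal curve to $\Sph^n$ has speed $O(e^{-t})$. The given curve thus has a limit $x_0\in\Sph^n$, and its past lies within distance $O(e^{-t})$ of $x_0$. Choose coordinates $x$ centered at $x_0$ with $\gamma_+(x_0)=4|dx|^2$, put $y=e^tx$, and use \eqref{EqMain}.
\end{proof}

\begin{rmk}\label{RmkSharp}
Condition (S1) cannot be relaxed. For solutions of the form $g=-dt^2+a(t)^2\gamma+e^{2\pi(t)}g_M$, $F=\bar F$, the internal part of \eqref{EqField} is
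\[
(a^ne^{q\pi}\pi')'=a^ne^{q\pi}\Psi(\pi),\qquad\Psi(\pi)=\Lambda+(1-\theta)be^{-2q\pi}-ke^{-2\pi}.
\]
Here $\Psi(0)=0$ and $\Psi'(0)=-m_0^2$, and if $m_0^2=0$ then $\Psi''(0)=4(q-1)k>0$. So if (S1) fails, $\Psi$ is positive on some interval $(0,\pi_1)$. Take time-symmetric data with $\pi(0)>0$ arbitrarily small, and with $a(0)$ determined by the Hamiltonian constraint. Then $\pi$ increases for as long as the solution exists and $\pi<\pi_1$, so $M$ moves away from its original size.

If the inequality in (S2) or (S3) is strictly reversed, then \eqref{EqMasses} or \eqref{EqMM} exhibits the known negative squared mass. We make no nonlinear claim in these two cases, or when equality holds in (S2) or (S3).
\end{rmk}

\end{document}
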